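\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Invariant subspaces for trace class perturbations of contractions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a trace class perturbation of a Hilbert space contraction has a nontrivial invariant subspace whenever its spectrum contains the unit circle. Thus the theorem of Brown, Chevreau and Pearcy is stable under trace class perturbations, and normality can be dropped from Pearcy's perturbation problem. The proof uses a family of functions of bounded type on which the perturbed operator acts as a difference quotient. These functions have a common denominator, which yields a contractive model from which invariant subspaces can be carried back. We also obtain the same conclusion for finite rank perturbations of polynomially bounded operators, extending the Hilbert space case of a theorem of Ambrozie and M\"uller.
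\end{abstract}

\section{Introduction}
Since the work of Scott Brown on subnormal operators \cite{Brown}, many invariant subspaces have been found by combining a functional calculus with a large spectrum. The central result of this kind is due to Brown, Chevreau and Pearcy \cite{BCP}: a contraction on a Hilbert space whose spectrum contains the unit circle $\T$ has a nontrivial invariant subspace. Ambrozie and M\"uller \cite{AM} later extended it to polynomially bounded operators. The reach of such theorems has become more interesting now that counterexamples to the general invariant subspace problem have been announced (see \cite{Quasi}).
\par\smallskip
The spectral hypothesis is preserved by compact perturbations, whereas the functional calculus can be destroyed by a perturbation of rank one. Our main result shows that the conclusion nevertheless survives. For operators $A$ and $K$ on a complex Hilbert space we prove that
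\begin{equation}\label{eq:main}
\|A\|\le 1,\quad \T\subset\sigma(A),\quad K \text{ of trace class}
\quad\Longrightarrow\quad A+K \text{ has a nontrivial invariant subspace}.
\end{equation}
The same holds if $A$ is only polynomially bounded, provided that the square roots of the singular values of $K$ are summable.
\par\smallskip
The best known instance of this question is a problem of Pearcy from 1975, in which $A$ is diagonal with eigenvalues dense in the unit disc and $K$ has rank one (see \cite[Section 1]{GG} for its wording). For a long time it was solved only under additional summability or regularity conditions \cite{FJKP}, \cite{FX}, \cite{PY}, \cite{GG}. Very recently, Guo, Jiang, Wang and Zhu \cite{GJWZ} settled it by showing, with the help of analytic capacity, that every trace class perturbation of a subnormal operator has a nontrivial invariant subspace. See also \cite{Roots} for square roots of such operators. All of these results concern perturbations of normal operators or of their restrictions. For a general contraction $A$, statement \eqref{eq:main} was, to our knowledge, open even when $K$ has rank one. It neither contains nor follows from the theorem of \cite{GJWZ}: we need the circle in the spectrum, but no normality of any kind. Both results cover the operators in Pearcy's problem.
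\par\smallskip
The idea of dividing by a function is suggested by Emmel's construction of operator models for functions of bounded type \cite{Emmel}. He splits an indefinite kernel into two definite ones and divides the associated space by a single function. Leibniz's formula shows that the difference-quotient operators
\[
D_wf(z)=\frac{f(z)-f(w)}{z-w}
\]
remain bounded after the division, because only the difference quotients of the divisor have to be controlled. The resulting model is a rank one perturbation, in the resolvent sense, of a self-adjoint relation in a Hilbert space. Here we start from the perturbed operator and look for the divisor.
\par\smallskip
Let $T=A+K$. We may assume that $\sigma(T)$ lies in the closed unit disc, since otherwise $T$ has an eigenvalue. The form $I-T^*T$ is indefinite, but it is bounded below by $-B^2$ for a Hilbert--Schmidt operator $B\ge0$. We attach to each vector $x$ the function
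\begin{equation}\label{eq:Phi}
\Phi_x(z)=B(I-zT)^{-1}x,\qquad\text{for which}\quad \Phi_{Tx}=D_0\Phi_x .
\end{equation}
First, we show that these functions are of bounded type with a common denominator. That is, there is a bounded analytic function $\delta$ such that every $\Phi_x$ lies in $\frac1\delta\cdot H^2$. Next, we put $h(z)=\overline{\delta(\overline z)}$ and define a bounded operator $X$ which plays the role of $h(T)$. The difference quotients of $h$ also act boundedly, and this gives
\begin{equation}\label{eq:introdq}
\|Xx-h(\lambda)x\|\le \frac{3}{1-|\lambda|}\,\|(T-\lambda)x\|,\qquad |\lambda|<1 .
\end{equation}
Finally, we observe that $T$ is a contraction on the space $\cS=\{x:\Phi_x\in H^2\}$, and that $X$ maps the whole space into $\cS$. Let $T_0$ be the part of this contraction in the closure of the range of $X$. If $\sigma(T_0)$ contains $\T$, then $T_0$ has an invariant subspace by \cite{BCP}, and its closure in the original space is still proper. If not, then \eqref{eq:introdq} bounds the resolvent of $T$ near an arc, and a contour integral gives a hyperinvariant subspace.
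\par\smallskip
Two comments are in order. First, the powers of $T$ may grow faster than any polynomial, so the dual algebra techniques of \cite{BCP} and \cite{AM} do not apply to $T$ directly. We use these theorems only through their statements. Second, the trace class is the exact limit of our construction, since a denominator need not exist for any non-summable sequence of singular values. We do not know whether \eqref{eq:main} itself holds for a larger ideal.
\par\smallskip
The paper is organized as follows. Section 2 collects the background. In Section 3 we prove the main theorem, assuming two statements that are established in Section 4. Section 5 treats polynomially bounded operators, and Section 6 contains examples.
\par\smallskip
Several ingredients are classical. The passage from an indefinite system to a contractive one in Section 4 is the Potapov--Ginzburg transform, and determinants are used as scalar multiples in the theory of weak contractions \cite[Chapter VIII]{SzNF}. Non-contractions and non-dissipative operators were studied through auxiliary contractive or dissipative models by Naboko \cite{Naboko} and by Makarov and Vasyunin \cite{MV}. The space $\cS$ is akin to Naboko's smooth vectors, and the case $X=0$ is related to the weak annihilators of \cite{KN}. The contour argument is that of Apostol \cite{Apostol}. Bourgain's theorem, which we need in Section 5, was applied to polynomially bounded operators in a similar way by Bercovici and Prunaru \cite{BP}.

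\section{Preliminaries}
\subsection{Invariant subspaces}
Throughout, $\cH$ is a separable complex Hilbert space, operators are bounded, and $\D$ is the open unit disc. Separability is no restriction, as every operator on a non-separable space has a nontrivial invariant subspace. Invariant subspaces are closed, and they are \emph{nontrivial} if they differ from $\{0\}$ and $\cH$. A subspace is \emph{hyperinvariant} for $T$ if it is invariant under every operator commuting with $T$. Two operators are \emph{quasisimilar} if they are intertwined in both directions by injective operators with dense range. An operator $A$ is \emph{polynomially bounded} if $\|p(A)\|\le c\sup_{\D}|p|$ for some constant $c$ and all polynomials $p$. By von Neumann's inequality, contractions have this property with $c=1$.

\begin{theorem}[\cite{BCP}, \cite{AM}]\label{thm:BCP}
Let $A$ be a contraction, or more generally a polynomially bounded operator, on a Hilbert space. If $\T\subset\sigma(A)$, then $A$ has a nontrivial invariant subspace.
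\end{theorem}

\subsection{Functions of bounded type and difference quotients}
We write $H^\infty$ and $H^2$ for the Hardy spaces of $\D$, and $H^2(\cH)$ for the $\cH$-valued version of $H^2$. Lebesgue measure on $\T$ is normalized, and $\dist(\,\cdot\,,H^\infty)$ is the distance in $L^\infty(\T)$. A nonzero function in $H^\infty$ has nonzero radial limits almost everywhere. The symbol $\mathcal O(\overline\D)$ denotes the functions that are analytic in a neighbourhood of $\overline\D$. For a function $f$ we put
\[
f_r(z)=f(rz)\quad(0<r<1),\qquad \check f(z)=f(\overline z)\quad(z\in\T).
\]
If $\sigma(T)\subset\overline\D$ and $f\in\mathcal O(\overline\D)$, then $f(T)$ is given by the Taylor series of $f$, which converges in norm.
\par\smallskip
If $\delta\in H^\infty$ has no zeros in $\D$, then the space $\frac1\delta\cdot H^2(\cH)$ consists of analytic functions of bounded type. Leibniz's formula gives
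\begin{equation}\label{eq:Leibniz}
\delta\cdot D_w\Big(\frac g\delta\Big)=D_wg-\frac{g(w)}{\delta(w)}\,D_w\delta,\qquad w\in\D .
\end{equation}
Hence $D_w$ acts boundedly on this space, however large $1/\delta$ is near $\T$. This is the principle of \cite[Section 3.1]{Emmel} in the setting of the disc.

\subsection{Trace class perturbations}
The operators we are interested in have an intrinsic description.

\begin{proposition}\label{prop:B}
An operator $T$ is the sum of a contraction and a trace class operator if and only if there is a Hilbert--Schmidt operator $B\ge0$ such that
\begin{equation}\label{eq:B}
T^*T\le I+B^2 .
\end{equation}
\end{proposition}
\begin{proof}
Let $T=A+K$ with $\|A\|\le1$ and $K$ of trace class. Then $E=T^*T-A^*A$ is self-adjoint and of trace class, and we can take $B=|E|^{1/2}$. Conversely, \eqref{eq:B} implies that $R=T(I+B^2)^{-1}$ is a contraction, and $T-R=RB^2$.
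\end{proof}

\begin{lemma}\label{lem:spectrum}
Let $\sigma(A)\subset\overline\D$, let $K$ be compact and let $T=A+K$. Then every point of $\sigma(T)\setminus\overline\D$ is an eigenvalue of $T$. If $\T\subset\sigma(A)$, then $\T\subset\sigma(T)$.
\end{lemma}
\begin{proof}
For $|\lambda|>1$ the operator $T-\lambda$ is Fredholm of index zero, which gives the first claim. Suppose that a disc $W$ centred on $\T$ lies in the resolvent set $\varrho(T)$. Then $A-\lambda$ is Fredholm on $W$ and invertible on $W\setminus\overline\D$. By the analytic Fredholm theorem, $\sigma(A)$ is discrete in $W$, so it does not contain $\T$.
\end{proof}

We also need the Fredholm determinant, for which we refer to \cite[Chapter 3]{Simon}. It is analytic along analytic trace class valued functions, and it vanishes exactly on non-invertible operators. If $\Theta$ is an invertible contraction and $\Theta-I$ is of trace class, then $|\det\Theta|^2$ is the product of the eigenvalues of $\Theta^*\Theta$. These all lie in $(0,1]$, and therefore
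\begin{equation}\label{eq:det}
|\det\Theta|\le1,\qquad |\det\Theta|\cdot\|\Theta^{-1}\|\le1 .
\end{equation}

\section{Invariant subspaces from contractive models}
By Lemma \ref{lem:spectrum}, statement \eqref{eq:main} is contained in the following theorem.

\begin{theorem}\label{thm:main}
Let $T$ be a trace class perturbation of a contraction such that $\T\subset\sigma(T)$. Then $T$ has a nontrivial invariant subspace. Moreover, $T$ has a nontrivial hyperinvariant subspace or is quasisimilar to a contraction whose spectrum contains $\T$.
\end{theorem}

The next definition provides our substitute for von Neumann's inequality.

\begin{definition}\label{def:den}
Let $\sigma(T)\subset\overline\D$. A function $\delta\in H^\infty$ without zeros in $\D$ and with $\|\delta\|_\infty\le1$ is a \emph{denominator} for $T$ if there is a constant $c$ such that
\begin{equation}\label{eq:den}
\|f(rT)\|\le c\Big(\|f\|_\infty+\dist\big(\check f/\delta_r,\,H^\infty\big)\Big)
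\qquad\text{for all } f\in\mathcal O(\overline\D),\ 0<r<1 .
\end{equation}
In this case we put $h(z)=\overline{\delta(\overline z)}$. A \emph{regularizer} of $T$ is a limit $X$, in the weak operator topology, of a sequence $h(r_n^2T)$ with $r_n\uparrow1$.
\end{definition}

A regularizer commutes with every operator that commutes with $T$. The difference quotients of $h$ are in general not divisible by $h$. They can nevertheless be inserted into \eqref{eq:den}, because the term that remains after division by $\delta$ is analytic.

\begin{proposition}\label{prop:X}
Let $\delta$ be a denominator for $T$. Then $\|h(r^2T)\|\le2c$ for $0<r<1$, so that regularizers exist. Every regularizer $X$ satisfies
\begin{equation}\label{eq:inside}
\|Xx-h(\lambda)x\|\le\frac{3c}{1-|\lambda|}\,\|(T-\lambda)x\|,\qquad \lambda\in\D,\ x\in\cH .
\end{equation}
Furthermore,
\begin{equation}\label{eq:outside}
\|(I-\overline\lambda T)^{-1}\|\le\frac{2c}{(1-|\lambda|)\,|h(\lambda)|},\qquad \lambda\in\D .
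\end{equation}
\end{proposition}
\begin{proof}
For $f=h_r$ we have $\check f=\overline{\delta_r}$ on $\T$, so $\check f/\delta_r$ is unimodular. Hence \eqref{eq:den} gives $\|h(r^2T)\|\le2c$. Bounded sets of operators on a separable space are relatively sequentially compact in the weak operator topology, so regularizers exist.
\par\smallskip
Now take $f=D_\lambda h_r$. Then $\|f\|_\infty\le 2/(1-|\lambda|)$, and on $\T$ we have
\[
\frac{\check f(z)}{\delta_r(z)}
=\frac{z}{1-\lambda z}\cdot\frac{\overline{\delta_r(z)}}{\delta_r(z)}
-\frac{z}{1-\lambda z}\cdot\frac{h_r(\lambda)}{\delta_r(z)} .
\]
The first term is bounded by $1/(1-|\lambda|)$, and the second belongs to $H^\infty$. Thus $\|f(rT)\|\le3c/(1-|\lambda|)$. Since
\[
h(r^2T)x-h(r\lambda)x=f(rT)(rT-\lambda)x ,
\]
we obtain \eqref{eq:inside} by letting $r=r_n\to1$ and using the weak lower semicontinuity of the norm.
\par\smallskip
Lastly, let $w=\overline\lambda$ and $f(z)=1/(1-wz)$. On $\T$ we have
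\[
\frac{\check f(z)}{\delta_r(z)}=\frac{z}{(z-w)\delta_r(z)}
=D_w\Big(\frac z{\delta_r}\Big)(z)+\frac{w}{(z-w)\,\delta(rw)} ,
\]
where the first term on the right belongs to $H^\infty$. Therefore
\[
\|(I-rwT)^{-1}\|\le\frac{2c}{(1-|w|)\,|\delta(rw)|}.
\]
Letting $r\to1$ gives \eqref{eq:outside}, because $|\delta(w)|=|h(\lambda)|$.
\end{proof}

The proofs of the next two statements are postponed to Section 4.

\begin{theorem}\label{thm:den}
Let $\sigma(T)\subset\overline\D$, and let \eqref{eq:B} hold with a Hilbert--Schmidt operator $B\ge0$. Then $T$ has a denominator with $c=1$ such that every associated regularizer $X$ satisfies
\begin{equation}\label{eq:square}
\sum_{k\ge0}\|BT^kXx\|^2\le\|x\|^2,\qquad x\in\cH .
\end{equation}
\end{theorem}

\begin{lemma}\label{lem:contour}
Let $\T\subset\sigma(T)\subset\overline\D$, and let $W$ be an open disc centred on $\T$ such that $W\setminus\T\subset\varrho(T)$. Suppose that for almost every $\zeta\in W\cap\T$
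\[
\|(T-t\zeta)^{-1}\|=O\big(|1-t|^{-1}\big)\qquad\text{as } t\to1,\ t\in\mathbb R\setminus\{1\}.
\]
Then $T$ has a nontrivial hyperinvariant subspace.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $T$ is not a scalar, an eigenvalue of $T$ or of $T^*$ yields a nontrivial hyperinvariant subspace. We may therefore assume that there are no such eigenvalues. Then $\sigma(T)\subset\overline\D$ by Lemma \ref{lem:spectrum}. Choose $B$ by Proposition \ref{prop:B}, a denominator $\delta$ by Theorem \ref{thm:den}, and a regularizer $X=\lim h(r_n^2T)$.

\par\medskip\noindent
\emph{1. There is a Hilbert space $\cS$, continuously embedded in $\cH$, on which $T$ acts as a contraction and which contains $X\cH$.}
\newline
Let $\cS$ consist of all $x\in\cH$ for which
\begin{equation}\label{eq:S}
\|x\|_{\cS}^2=\|x\|^2+\sum_{k\ge0}\|BT^kx\|^2
\end{equation}
is finite. This is the graph norm of the closed operator $x\mapsto(BT^kx)_{k\ge0}$, so $\cS$ is a Hilbert space. By \eqref{eq:B},
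\[
\|Tx\|_{\cS}^2\le\|x\|^2+\|Bx\|^2+\sum_{k\ge1}\|BT^kx\|^2=\|x\|_{\cS}^2 .
\]
The inclusion $X\cH\subset\cS$ follows from \eqref{eq:square}.
\par\smallskip
By the closed graph theorem, $X$ is bounded from $\cH$ to $\cS$. Let $\cS_0$ be the closure of $X\cH$ in $\cS$. It is invariant under $T$, and we write $T_0$ for the restriction of $T$ to $\cS_0$.

\par\medskip\noindent
\emph{2. If $\cM$ is a nontrivial invariant subspace of $T_0$, then its closure in $\cH$ is a nontrivial invariant subspace of $T$.}
\newline
We first show that $X\cM\subset\cM$. Let $m\in\cM$. The Taylor series of $h(r_n^2\,\cdot\,)$ converges uniformly on $\overline\D$, and $T_0$ is polynomially bounded. Hence the vectors $h(r_n^2T)m$ lie in $\cM$ and form a bounded sequence in $\cS$. A subsequence converges weakly in $\cS$ to an element of $\cM$. It also converges weakly in $\cH$, so this element is $Xm$.
\par\smallskip
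The closure of $\cM$ in $\cH$ is nonzero and invariant under $T$. Suppose that it equals $\cH$. As $X\colon\cH\to\cS$ is continuous and $\cM$ is closed in $\cS$, it follows that $X\cH\subset\cM$. Then $\cM=\cS_0$, which is a contradiction.

\par\medskip\noindent
\emph{3. If $\cS_0=\{0\}$ or $\T\not\subset\sigma(T_0)$, then $T$ has a nontrivial hyperinvariant subspace.}
\newline
In both cases there are a disc $W$ centred on $\T$ and a constant $c_1$ such that $\|y\|_{\cS}\le c_1\|(T-\lambda)y\|_{\cS}$ for all $y\in\cS_0$ and $\lambda\in W$. Taking $y=Xx$ and using $(T-\lambda)X=X(T-\lambda)$, we get
\[
\|Xx\|\le c_2\|(T-\lambda)x\|,\qquad x\in\cH,\ \lambda\in W .
\]
Together with \eqref{eq:inside}, this yields
\[
|h(\lambda)|\,\|x\|\le\frac{c_2+3c}{1-|\lambda|}\,\|(T-\lambda)x\|,\qquad x\in\cH,\ \lambda\in W\cap\D .
\]
Since $h$ has no zeros, $T-\lambda$ is bounded below. Its range is dense, because $T^*$ has no eigenvalues. Hence $W\setminus\T\subset\varrho(T)$ and
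\[
\|(T-\lambda)^{-1}\|\le\frac{c_2+3c}{(1-|\lambda|)\,|h(\lambda)|},\qquad\lambda\in W\cap\D .
\]
By \eqref{eq:outside}, a bound of the same form holds at the reflected point $1/\overline\lambda$, which lies on the same ray as $\lambda$. The radial limit of $h$ is nonzero almost everywhere, so Lemma \ref{lem:contour} applies.

\par\medskip\noindent
\emph{4. Conclusion.}
\newline
By Step 3 we may assume that $\cS_0\neq\{0\}$ and $\T\subset\sigma(T_0)$. Then $T_0$ has a nontrivial invariant subspace by Theorem \ref{thm:BCP}, and so does $T$ by Step 2. Moreover $X\ne0$, and the kernel of $X$ and the closure of its range in $\cH$ are hyperinvariant for $T$. If both are trivial, then $X\colon\cH\to\cS_0$ and the inclusion $\cS_0\to\cH$ are injective with dense range. In that case $T$ is quasisimilar to $T_0$.
\end{proof}

\subsection{A general transfer principle}
The operator $B$ was used only to produce $\delta$ and $\cS$. The rest of the argument proves the following statement, which we need in Section 5.

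\begin{theorem}\label{thm:transfer}
Let $\T\subset\sigma(T)\subset\overline\D$, and suppose that $T$ has a denominator with regularizer $X$. Assume that there is a Hilbert space $\cS$, continuously embedded in $\cH$, such that
\begin{itemize}
\item[(i)] $T\cS\subset\cS$, and $T$ is polynomially bounded on $\cS$,
\item[(ii)] $X\cH\subset\cS$.
\end{itemize}
Then $T$ has a nontrivial invariant subspace.
\end{theorem}
\begin{proof}
We may assume that $T^*$ has no eigenvalues. Define $\cS_0$ and $T_0$ as above. Steps 2--4 use only (i), (ii), Proposition \ref{prop:X}, Lemma \ref{lem:contour} and Theorem \ref{thm:BCP}, so they apply without change.
\end{proof}

\section{The proofs of Theorem \ref{thm:den} and Lemma \ref{lem:contour}}
\subsection{The common denominator}
Inequality \eqref{eq:B} allows the orbit of a vector to gain energy at the rate $\|BT^kx\|^2$. We treat the sequence $(BT^kx)$ as the input of a linear system, which then becomes contractive. Put
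\[
C=(I+B^2)^{1/2},\qquad R=TC^{-2},\qquad\text{so that}\quad T=R+RB^2 .
\]
By \eqref{eq:B} we have $\|TC^{-1}\|\le1$. As $B$ and $C$ commute, it follows that for all $x,y\in\cH$
\begin{equation}\label{eq:energy}
\begin{split}
\|R(x+By)\|^2+\|C^{-1}(y-Bx)\|^2&\le\|C^{-1}(x+By)\|^2+\|C^{-1}(y-Bx)\|^2\\
&=\|x\|^2+\|y\|^2 .
\end{split}
\end{equation}
In particular, $R$ is a contraction. For $z\in\D$ we define
\[
\Theta(z)=C^{-1}\big(I-zB(I-zR)^{-1}RB\big),\qquad \Lambda(z)=C^{-1}B(I-zR)^{-1}.
\]

\begin{lemma}\label{lem:system}
The following statements hold.
\begin{itemize}
\item[(i)] $\|\Theta(z)\|\le1$ for all $z\in\D$.
\item[(ii)] $\|\Lambda(\cdot)x\|_{H^2(\cH)}\le\|x\|$ for all $x\in\cH$.
\item[(iii)] $\big\|\sum_{j=0}^{n-1}R^{j+1}B\eta_j\big\|^2\le\sum_{j=0}^{n-1}\|\eta_j\|^2$ for all $\eta_0,\dots,\eta_{n-1}\in\cH$.
\end{itemize}
\end{lemma}
\begin{proof}
Given $x_0\in\cH$ and a finitely supported sequence $(y_k)_{k\ge0}$ in $\cH$, set
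\[
x_{k+1}=R(x_k+By_k),\qquad u_k=C^{-1}(y_k-Bx_k).
\]
Summing \eqref{eq:energy} over $k<n$ gives
\[
\|x_n\|^2+\sum_{k<n}\|u_k\|^2\le\|x_0\|^2+\sum_{k<n}\|y_k\|^2 .
\]
The generating functions $u(z)=\sum u_kz^k$ and $y(z)=\sum y_kz^k$ are related by $u=\Theta y-\Lambda x_0$. For $x_0=0$ we see that multiplication by $\Theta$ is a contraction on $H^2(\cH)$, which gives (i). For $y=0$ we get (ii). The choice $x_0=0$ and $y_k=\eta_{n-1-k}$ for $k<n$ gives (iii).
\end{proof}

\begin{proposition}\label{prop:delta}
Under the assumptions of Theorem \ref{thm:den}, the function $\delta=\det\Theta$ is analytic and without zeros in $\D$, and $\|\delta\|_\infty\le1$. The functions $\Phi_x$ from \eqref{eq:Phi} satisfy
\[
\|\delta\,\Phi_x\|_{H^2(\cH)}\le\|x\|,\qquad x\in\cH .
\]
\end{proposition}
\begin{proof}
As $B$ is Hilbert--Schmidt, $\Theta-I$ is an analytic function with values in the trace class. Recall that $I-PQ$ is invertible if and only if $I-QP$ is. Hence $\Theta(z)$ is invertible if and only if
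\[
I-z(I-zR)^{-1}RB^2=(I-zR)^{-1}(I-zT)
\]
is invertible. This holds for all $z\in\D$, since $\sigma(T)\subset\overline\D$. So $\delta$ is analytic and has no zeros. Lemma \ref{lem:system}(i) and \eqref{eq:det} show that $|\delta|\le1$ and $\|\delta\,\Theta^{-1}\|\le1$ in $\D$.
\par\smallskip
Next we apply $C^{-1}B$ to the resolvent identity
\[
(I-zT)^{-1}x-z(I-zR)^{-1}RB^2(I-zT)^{-1}x=(I-zR)^{-1}x .
\]
This gives $\Theta\,\Phi_x=\Lambda x$. Thus $\delta\,\Phi_x=\delta\,\Theta^{-1}\Lambda x$, and the claim follows from Lemma \ref{lem:system}(ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:den}]
Let $\delta$ be as in Proposition \ref{prop:delta}. Fix $x\in\cH$, $0<r<1$ and a function $f(z)=\sum a_nz^n$ in $\mathcal O(\overline\D)$. Put $\Psi=\delta\,\Phi_x$, and consider on $\T$ the continuous function
\[
\psi(z)=\check f(z)\,\Phi_x(rz)=\frac{\check f(z)}{\delta_r(z)}\,\Psi_r(z),
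\qquad\text{where}\quad \|\Psi_r\|_{H^2(\cH)}\le\|x\| .
\]
Since $\Phi_x(rz)=\sum_kr^kz^kBT^kx$, the Fourier coefficients of $\psi$ are
\[
\psi_{-j-1}=\sum_{k\ge0}a_{j+k+1}\,r^kBT^kx\quad(j\ge0),\qquad
\psi_k=r^kBT^kf(rT)x\quad(k\ge0).
\]
We have $T^n-R^n=\sum_{j+k=n-1}R^{j+1}B^2T^k$. Multiplying by $a_nr^n$ and summing the absolutely convergent series, we obtain
\[
f(rT)x=f(rR)x+\sum_{j\ge0}R^{j+1}B\big(r^{j+1}\psi_{-j-1}\big).
\]
By von Neumann's inequality and Lemma \ref{lem:system}(iii),
\[
\|f(rT)x\|\le\|f\|_\infty\|x\|+\Big(\sum_{j\ge0}\|\psi_{-j-1}\|^2\Big)^{1/2}.
\]
For any $g\in H^\infty$ the function $g\Psi_r$ lies in $H^2(\cH)$. Hence $\psi$ has the same negative Fourier coefficients as $(\check f/\delta_r-g)\Psi_r$, and the last term is at most $\|\check f/\delta_r-g\|_\infty\|x\|$. Taking the infimum over $g$ proves \eqref{eq:den} with $c=1$.
\par\smallskip
Finally, let $f=h_r$. Then $\check f/\delta_r$ is unimodular, so the $L^2$-norm of $\psi$ is at most $\|x\|$. The coefficients with nonnegative index give
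\[
\sum_{k\ge0}r^{2k}\|BT^kh(r^2T)x\|^2\le\|x\|^2 .
\]
We truncate the sum, let $r=r_n\to1$, and then remove the truncation. This proves \eqref{eq:square}.
\end{proof}

\subsection{Cutting the spectrum along two radii}
\begin{proof}[Proof of Lemma \ref{lem:contour}]
Choose two disjoint annular sectors
\[
\Sigma_k=\{te^{\mathrm i\theta}:|t-1|\le\varepsilon,\ \alpha_k\le\theta\le\beta_k\}\subset W,\qquad \alpha_k<\beta_k,\quad k=1,2,
\]
such that the resolvent estimate holds at the four points $e^{\mathrm i\alpha_k}$ and $e^{\mathrm i\beta_k}$. Put $p_k(\lambda)=(\lambda-e^{\mathrm i\alpha_k})(\lambda-e^{\mathrm i\beta_k})$. The function $p_k(\lambda)(\lambda-T)^{-1}$ is bounded and continuous on $\partial\Sigma_k$ with two points removed. Hence
\[
Q_k=\frac1{2\pi\mathrm i}\int_{\partial\Sigma_k}p_k(\lambda)(\lambda-T)^{-1}\,\mathrm d\lambda
\]
is a bounded operator, and it commutes with every operator that commutes with $T$.
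\par\smallskip
The two contours have positive distance, and each lies outside the other. We insert the identity
\[
(\lambda-T)^{-1}(\mu-T)^{-1}=\frac{(\lambda-T)^{-1}-(\mu-T)^{-1}}{\mu-\lambda}
\]
into the double integral for $Q_1Q_2$, and integrate the first term in $\mu$ and the second in $\lambda$. Cauchy's theorem then shows that $Q_1Q_2=0$.
\par\smallskip
Let $\zeta\in\T$ be an interior point of $\Sigma_k$. It is a boundary point of $\sigma(T)$, so there are unit vectors $x_n$ with $(T-\zeta)x_n\to0$. By Cauchy's formula,
\[
Q_kx_n-p_k(\zeta)x_n=\frac1{2\pi\mathrm i}\int_{\partial\Sigma_k}\frac{p_k(\lambda)}{\lambda-\zeta}\,(\lambda-T)^{-1}(T-\zeta)x_n\,\mathrm d\lambda\longrightarrow0 .
\]
As $p_k(\zeta)\neq0$, both $Q_1$ and $Q_2$ are nonzero. Thus $\ker Q_1$ is a nontrivial hyperinvariant subspace.
\end{proof}

\section{Perturbations of polynomially bounded operators}
A polynomially bounded operator need not be similar to a contraction \cite{Pisier}, so the next result does not follow from Theorem \ref{thm:main}. It applies in particular to all perturbations of finite rank.

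\begin{theorem}\label{thm:pb}
Let $A$ be polynomially bounded, and let $K$ be a compact operator whose singular values satisfy $\sum_j s_j^{1/2}<\infty$. If the spectrum of $T=A+K$ contains $\T$, then $T$ has a nontrivial invariant subspace.
\end{theorem}

We use Bourgain's theorem that operators from the disc algebra into a Hilbert space are $2$-summing \cite{Bourgain}. Combined with Pietsch's domination theorem, it reads as follows.

\begin{theorem}[Bourgain]\label{thm:Bourgain}
There is an absolute constant $\kappa$ with the following property. For every bounded linear map $L$ from the disc algebra into a Hilbert space there is a probability measure $\mu$ on $\T$ such that $\|Lf\|\le\kappa\|L\|\,\|f\|_{L^2(\mu)}$ for all $f$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:pb}]
By Lemma \ref{lem:spectrum} we may assume that $\sigma(T)\subset\overline\D$. We will represent $T$ as a quotient of a restriction of $A\oplus\bT$, where $\bT$ is a trace class perturbation of a contraction.

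\par\medskip\noindent
\emph{1. A factorization of $K$.}
\newline
Write $K=\sum_js_j\langle\,\cdot\,,v_j\rangle u_j$ with unit vectors $u_j$ and $v_j$. The adjoint $A^*$ is polynomially bounded as well. By Theorem \ref{thm:Bourgain} there are probability measures $\mu_j,\nu_j$ on $\T$ and a constant $c_0$ such that
\[
\|p(A)u_j\|\le c_0\|p\|_{L^2(\mu_j)},\qquad \|p(A^*)v_j\|\le c_0\|p\|_{L^2(\nu_j)}
\]
for all $j$ and all polynomials $p$. Let $P^2(\mu)$ denote the closure of the polynomials in $L^2(\mu)$, and put $\cU=\bigoplus_jP^2(\mu_j)$ and $\cV=\bigoplus_jP^2(\nu_j)$. Let $S_1$ and $S_2$ be the isometries of multiplication by $z$ on $\cU$ and $\cV$. By the Cauchy--Schwarz inequality, the formulas
\[
F(p_j)_j=\sum_js_j^{1/4}p_j(A)u_j,\qquad G^*(p_j)_j=\sum_js_j^{1/4}p_j(A^*)v_j
\]
define bounded operators $F\colon\cU\to\cH$ and $G\colon\cH\to\cV$. Let $1_j$ be the constant function $1$ in the $j$-th summand of $\cU$ or $\cV$, and put $K_0=\sum_js_j^{1/2}\langle\,\cdot\,,1_j\rangle1_j\colon\cV\to\cU$. Then $K_0$ is of trace class, and
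\[
FS_1=AF,\qquad GA=S_2^*G,\qquad K=FK_0G .
\]

\par\medskip\noindent
\emph{2. The operator $\bT$.}
\newline
On $\cU\oplus\cV$ we define
\[
\bT=\begin{pmatrix}S_1+K_0GF&K_0\\0&S_2^*\end{pmatrix}.
\]
This is a trace class perturbation of the contraction $S_1\oplus S_2^*$. Let $|\lambda|>1$. The operator $S_1+K_0GF-\lambda$ is invertible if and only if
\[
I+K_0GF(S_1-\lambda)^{-1}=I+K_0G(A-\lambda)^{-1}F
\]
is invertible. This is the case, because $I+FK_0G(A-\lambda)^{-1}=(T-\lambda)(A-\lambda)^{-1}$ is invertible. Thus $\sigma(\bT)\subset\overline\D$, and Theorem \ref{thm:den} provides a denominator $\delta$ for $\bT$. Let $\cS_{\bT}$ be the space \eqref{eq:S} for $\bT$. As in Step 1 of the proof of Theorem \ref{thm:main}, $\bT$ is a contraction on $\cS_{\bT}$, and this space contains the range of every regularizer of $\bT$.

\par\medskip\noindent
\emph{3. Passing to $T$.}
\newline
Consider the closed subspace
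\[
\cL=\{(x,(w,Gx)):x\in\cH,\ w\in\cU\}\subset\cH\oplus(\cU\oplus\cV)
\]
and the bounded map $q\colon\cL\to\cH$ given by $q(x,(w,Gx))=x+Fw$. Since $GA=S_2^*G$, the subspace $\cL$ is invariant under $A\oplus\bT$. Moreover, $q(A\oplus\bT)=Tq$ on $\cL$, because
\[
Ax+F(S_1w+K_0GFw+K_0Gx)=(A+K)(x+Fw).
\]
It follows that
\begin{equation}\label{eq:lift}
f(T)x=q\big(f(A)x,\ f(\bT)(0,Gx)\big),\qquad f\in\mathcal O(\overline\D),\ x\in\cH .
\end{equation}
As $A$ is polynomially bounded, \eqref{eq:lift} shows that $\delta$ is a denominator for $T$. Choose $r_n\uparrow1$ such that $h(r_n^2A)$ and $h(r_n^2\bT)$ converge in the weak operator topology, say to $X_A$ and $\mathbf X$. By \eqref{eq:lift}, $T$ has the regularizer
\[
Xx=q\big(X_Ax,\ \mathbf X(0,Gx)\big).
\]
Here the argument of $q$ lies in $\cL$, because $\cL$ is weakly closed.
\par\smallskip
Now let $\cL_0=\cL\cap(\cH\oplus\cS_{\bT})$. This is a closed subspace of $\cH\oplus\cS_{\bT}$. It is invariant under $A\oplus\bT$, which is polynomially bounded on it. Equip $\cS=q(\cL_0)$ with the quotient norm. Then $\cS$ is a Hilbert space continuously embedded in $\cH$, the operator $T$ is polynomially bounded on $\cS$, and $X\cH\subset\cS$. An application of Theorem \ref{thm:transfer} completes the proof.
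\end{proof}

\begin{remark}
The condition $\sum s_j^{1/2}<\infty$ is used only in Step 1. We do not know whether Theorem \ref{thm:pb} holds for all trace class operators $K$.
\end{remark}

\section{Examples}
\subsection{The difference quotient on a divided Hardy space}
Let $\delta\in H^\infty$ have no zeros in $\D$. By \eqref{eq:Leibniz}, the operator $D_0$ on $\frac1\delta\cdot H^2$ is unitarily equivalent to
\[
Tg=D_0g-\frac{g(0)}{\delta(0)}\,D_0\delta,\qquad g\in H^2,
\]
which is a rank one perturbation of the backward shift. For $w\in\D$, the inverse of $I-wD_0$ is $f\mapsto D_w(zf)$, and it is bounded on $\frac1\delta\cdot H^2$ by \eqref{eq:Leibniz}. Hence $\T\subset\sigma(T)\subset\overline\D$. On the other hand, $(T^n1)(0)/\delta(0)$ is the $n$-th Taylor coefficient of $1/\delta$. For $\delta(z)=\exp\big(-\frac{1+z}{1-z}\big)$ these coefficients are not bounded by any power of $n$, so neither is $\|T^n\|$. Thus even a rank one perturbation which creates no spectrum outside $\overline\D$ can be far from power bounded.

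\subsection{Pearcy's problem without normality}
A diagonal operator with eigenvalues dense in $\D$ is a contraction with spectrum $\overline\D$. Theorem \ref{thm:main} therefore gives a solution of Pearcy's problem which does not use analytic capacity.
\par\smallskip
For an example of a different nature, let $A=\bigoplus_{n\ge2}J_n$, where $J_n$ is the nilpotent Jordan block of size $n$. Then $\|A\|=1$ and $\sigma(A)=\overline\D$, so $A+K$ has a nontrivial invariant subspace for every trace class operator $K$. The self-commutator $A^*A-AA^*$ has the eigenvalues $1$ and $-1$ with infinite multiplicity. Consequently, neither $A+K$ nor its adjoint is a compact perturbation of a subnormal, or even of a hyponormal, operator.

\subsection{Roots}
Suppose that $\T\subset\sigma(T)$ and that some power $T^n$ is a trace class perturbation of a contraction. Then $T$ has a nontrivial invariant subspace. Indeed, Proposition \ref{prop:B} gives $\|T^nx\|^2\le\|x\|^2+\|Bx\|^2$ with a Hilbert--Schmidt operator $B$. In the equivalent Hilbert norm $\|x\|_1^2=\sum_{k=0}^{n-1}\|T^kx\|^2$ we have
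\[
\|Tx\|_1^2=\|x\|_1^2+\|T^nx\|^2-\|x\|^2\le\|x\|_1^2+\|Bx\|^2 .
\]
Thus \eqref{eq:B} holds in the new norm, with $B$ replaced by the modulus of $B\colon(\cH,\|\cdot\|_1)\to\cH$, and Theorem \ref{thm:main} applies.

\subsection{Beyond the trace class}
Let $\varepsilon_k\ge0$ satisfy $\varepsilon_k\to0$ and $\sum\varepsilon_k=\infty$. Consider the weighted shift $Te_k=(1+\varepsilon_k)e_{k+1}$, $k\ge0$. Its spectrum is $\overline\D$, and it differs from the unilateral shift by an operator with singular values $\varepsilon_k$.
\par\smallskip
Suppose that $T$ has a denominator, and let $X$ be a regularizer. Applying \eqref{eq:den} to $f=z^nh_r$ gives $\|T^nX\|\le2c$ for all $n$. Since $\|T^nx\|\to\infty$ for every $x\neq0$, this forces $X=0$. However, $\langle Xe_0,e_0\rangle=h(0)\neq0$. Hence $T$ has no denominator, and the summability condition in Theorem \ref{thm:den} cannot be weakened.

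\end{document}
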